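\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,ruled]{algorithm2e}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\clip}{\mathrm{clip}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Sweep}{\mathsf{Sweep}}
\newcommand{\Fit}{\mathsf{Fit}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Span Recovery for Polynomial Phases with Applications to Agnostically Learning Polynomial Threshold Functions\\ in Polynomial Time}
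\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A polynomial threshold function (PTF) of degree $d$ is the sign of a real polynomial of degree $d$ in $n$ variables. To learn PTFs \textit{agnostically} is to predict arbitrary labels with error at most $\opt+\eps$, where $\opt$ is the error of the best PTF. Already for $d=2$ and Gaussian or uniform Boolean inputs, the known algorithms take time $n^{\poly(1/\eps)}$, even if they may query the labels. We show that for every fixed $d$ the problem can be solved in time $\poly(n,1/\eps)$ with non-adaptive queries, under any unknown product distribution on $\R^n$. The same holds for arbitrary functions of a constant number of PTFs, and for square-loss regression with sums of monotone activations of degree-$d$ polynomials of polynomially bounded total weight. Our method resembles span recovery, in which a hidden subspace is obtained from a few random gradients. The gradients that arise from PTFs can span a space of exponential dimension. We show that a few of them nevertheless suffice if the coefficients in the span may be complex exponentials of polynomials of degree $d-1$, and that such a span can be recovered without finding the coefficients.
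\end{abstract}

\section{Introduction}

Suppose that we can evaluate an unknown function $f:\R^n\to\{-1,1\}$ at points of our choice, and that we want a predictor which agrees with $f$ on as many inputs as possible. In \textit{agnostic learning} \cite{Hau92,KSS94}, nothing is assumed about $f$. Instead we fix a class of models and an input distribution $\mu$, and we ask for error $\opt+\eps$, where $\opt$ is the least error of any model in the class. The predictor must be an explicit circuit that makes no further calls to $f$. In this work the models are the \textit{polynomial threshold functions} (PTFs) $\sign(P(x))$, where $P$ is any real polynomial of degree at most $d$.

Most of what is known about this problem concerns learning from random examples. Polynomial regression \cite{KKMS08} takes time $n^{\poly(1/\eps)}$ for fixed $d$ under the uniform distribution on $\{-1,1\}^n$ \cite{DHK10}, and time $n^{\widetilde O(d^2/\eps^2)}$ under the Gaussian distribution \cite{KOS08,Kan11,PSW26}. In the Gaussian case, statistical query and cryptographic lower bounds indicate that the exponent must grow with $1/\eps$ \cite{DKPZ21,DKR23,Tie23}. Polynomial-time algorithms are known with weaker guarantees, such as error $O(\opt^{1-c})+\eps$ for any fixed $c>0$ \cite{DKS18,DKKLZ24}. Intersections of degree-two PTFs were recently studied in \cite{DKM26}.

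Whether queries help was asked for halfspaces (the case $d=1$) in \cite{Fel09,GKK08}. Under the Gaussian distribution, \cite{DKKTZ24} shows that they do, with an algorithm that runs in time $\poly(n)2^{\poly(1/\eps)}$. That algorithm extends to models which depend on few linear forms. However, a quadratic form may depend on all $n$ directions, in which case the method gives no improvement over regression. On the hypercube, \cite{GKM12} learns functions of $k$ halfspaces from noiseless queries in time $O((nk/\eps)^{k+1})$. For circuits made of a sublinear number of low-degree PTF gates, \cite{Kar24} gives an agnostic query algorithm that improves on the trivial running time $2^n$ by a factor of about $2^{n/(d+1)}$. These results leave open whether PTFs of any degree $d\ge2$ can be agnostically learned with queries in time $\poly(n,1/\eps)$. The usual reduction to halfspaces, which treats monomials as features, does not apply: the features are dependent, and most feature vectors correspond to no input that could be queried.

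Our use of a few random probes follows the \textit{span recovery} method of Jayaram, Woodruff and Zhang \cite{JWZ20}. If a network reads its input through a matrix with few rows, then all its gradients lie in the row span of that matrix, and gradients at a few random points reveal much or all of this span. The same idea applies at any \textit{cut} $x=(u,y)$ of the input into a prefix and a suffix. With $u$ in one-hot encoding, the gradient of $f$ with respect to the prefix is the restriction $f(\cdot,y)$. When $f$ has low rank across the cut, a few random restrictions therefore account for most others. Algorithms that move a cut from left to right while keeping a short summary of the prefix are well known. They include the algorithms for finding heavy Fourier coefficients \cite{GL89,KM93}, the prefix covers of \cite{GKM12}, and the tomography of matrix product states \cite{CPF10}. The agnostic version of the last of these, due to \cite{BBK25}, is the closest to our algorithm in outline.

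Unfortunately, quadratic PTFs are far from having low rank. The singular values of the kernel $\sign(u_1y_1+\dots+u_my_m)$ are the absolute values of the Fourier coefficients of majority. For fixed $j$ and large odd $m$, the levels from $j$ to $2j$ carry weight $\Omega(j^{-1/2})$ \cite{OD14}, and each squared coefficient there is $O(m^{-j})$. Squared error $\eps$ thus requires rank $m^{\Omega(1/\eps^2)}$. Over finite fields, higher degrees have been handled by quadratic and cubic Goldreich--Levin algorithms \cite{TW14,KLT23,BC25}. These use the fact that translations preserve the uniform distribution and that differences along translations lower the degree. No such symmetry is available for real polynomials under a general product distribution.

\subsection{Our Contributions}

We show that PTFs of every constant degree can be agnostically learned with queries in polynomial time.

\paragraph{Theorem \ref{thm:main} (informal)}{\it Let $\mu$ be an unknown product distribution on $\R^n$, and let $f:\R^n\to\{-1,1\}$ be arbitrary. Given samples from $\mu$ and non-adaptive queries to $f$, one can find in time $(n/\eps)^{2^{O(d)}}$ a circuit $h$ such that, with high probability,
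\[\Pr_{x\sim\mu}[h(x)\ne f(x)]\le\inf_{\deg P\le d}\Pr_{x\sim\mu}[\sign(P(x))\ne f(x)]+\eps.\]
In time $(nk/\eps)^{k2^{O(d)}}$, the same guarantee holds against all Boolean functions of $k$ PTFs of degree $d$.}
\vspace{.1in}

No condition is placed on the coefficients of $P$, or on the moments or densities of the marginals of $\mu$. The theorem includes $d=1$, where ordinary spans suffice; our contribution is the passage to $d\ge2$. Its full statement also gives polynomial-time algorithms for majorities of polynomially many PTFs and for networks with one hidden layer of polynomial units (Corollary \ref{cor:apps}).

The theorem rests on a result about \textit{phases} $e^{2\pi\sqrt{-1}P(x)}$. After the coordinates are discretized, every PTF is a linear combination of phases of the same degree with polynomially bounded total weight. By boosting, it is then enough to predict any function that correlates with a phase.

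\paragraph{Theorem \ref{thm:phase} (informal)}{\it Suppose that $f:[q]^n\to[-1,1]$ has correlation at least $\eps$ with some phase of degree $d$ under a product distribution. Then with samples and non-adaptive queries one can find, in time $(nq/\eps)^{2^{O(d)}}$, a circuit $h:[q]^n\to[-1,1]$ with $\E[fh]\ge\eps^2/4$.}
\vspace{.1in}

The ratio of any two restrictions $g(\cdot,y)$ and $g(\cdot,y')$ of a degree-$d$ phase $g$ is a phase of degree $d-1$. So the restrictions of $g$ have a one-dimensional span, provided that phases of degree $d-1$ count as scalars. At each cut we draw a few random restrictions of $f$ and fit an explicit model to each. We refine the models until their residuals are nearly orthogonal to the span, in this wider sense, of the models at the previous cut \textit{and} of the models being fitted. The algorithm for degree $d-1$ is used to enforce this condition. A certain combination of the models, with coefficients that depend on the unknown phase, then has a squared error that hardly increases as the cut moves. We cannot compute this combination at intermediate cuts. At the last cut, however, all its coefficients are equal and can be factored out.

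Several tools are borrowed. Lowering the degree by comparing restrictions is the differencing argument of \cite{BNS92,Gow01}. The fitting step is an energy increment in the style of \cite{FK99,TTV09}, and testing a residual against the model itself is familiar from calibration \cite{HKRR18}. Expanding thresholds into phases is a standard device (see, e.g., \cite{GKM15}), and our boosting step follows \cite{KK09,Fel10}. We prove the versions of these tools that we need.

We remark that the main features of the setting appear to be necessary. Queries are needed by \cite{DKR23,Tie23}. Some assumption on $\mu$ is needed, since without one queries do not help \cite{Fel09} and halfspaces are hard to learn under lattice assumptions \cite{Tie23}. Our hypothesis is not itself a PTF, and under the small-set expansion hypothesis this cannot be avoided for $d=1$ \cite{DKKTZ24}. Our exponents are large, and we have not tried to optimize them.

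\section{Preliminaries}

\paragraph{Notation}
Throughout, $\mu=\mu_1\times\dots\times\mu_n$ is a product distribution on $\Omega=\Omega_1\times\dots\times\Omega_n$, and all functions are measurable. We write $\Omega_{\le i},\mu_{\le i}$ for the first $i$ factors and $\Omega_{>i},\mu_{>i}$ for the others. An empty product is a single point. A function on $\Omega_{\le i}$ is also regarded as a function on any longer prefix. For complex-valued functions, $\ip{F}{G}=\E_\mu[F\overline G]$ and $\|F\|=\ip FF^{1/2}$. We set $e(t)=e^{2\pi\sqrt{-1}\,t}$, $\sign(0)=1$, and $\clip(t)=\max\{-1,\min\{1,t\}\}$.

\paragraph{Query Access}
An algorithm can draw independent samples from $\mu$, and has no other information about it. A query at $x$ returns a label $Y\in[-1,1]$, drawn afresh from a distribution that depends only on $x$. We write $f(x)=\E[Y\mid x]$ and call this an \textit{oracle for $f$}. Deterministic labels are a special case. Queries are \textit{non-adaptive} if all their locations can be fixed before any label is seen. Running time counts arithmetic operations and comparisons.

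\paragraph{Gradient Information}
Suppose for the moment that $\Omega_{\le i}$ is finite. The function $(z,y)\mapsto\sum_u z_uf(u,y)$ agrees with $f$ when $z$ is the one-hot encoding of the prefix $u\in\Omega_{\le i}$. Its gradient in $z$ is the vector $f(\cdot,y)$. Drawing random suffixes $y$ is therefore the analogue of drawing random gradients in \cite{JWZ20}. These vectors have exponential length, so we will replace them by small circuits. From now on we call them restrictions, and we do not assume that $\Omega$ is finite.

\section{Functions that Correlate with a Polynomial Phase}\label{sec:phase}

In this section we are given maps $c_i:\Omega_i\to[q]$, whose fibers we call \textit{cells}. If $\Omega_i=[q]$, then $c_i$ is the identity. A function $P:\Omega\to\R$ has \textit{order $d$} if
\[P(x)=\sum_{I\subseteq[n],\ |I|\le d}P_I\big((c_i(x_i))_{i\in I}\big)\]
for some real functions $P_I$. Let $\cP_d(\Omega)$ be the set of \textit{phases} $e(P)$ with $P$ of order $d$. This set is closed under products and conjugation, and $\cP_0(\Omega)$ consists of the constants of modulus one. Define
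\[\|F\|_{[d]}=\max_{g\in\cP_d(\Omega)}|\ip Fg|.\]
The maximum is attained because $\cP_d(\Omega)$ is a continuous image of a finite-dimensional torus. We use the same notation on each $\Omega_{\le i}$. The following is the property of phases on which the algorithm depends.

\begin{lemma}\label{lem:ratio}
Let $d\ge1$, $g\in\cP_d(\Omega)$, $0\le j\le n$ and $y,y'\in\Omega_{>j}$. Then the function $u\mapsto g(u,y)\overline{g(u,y')}$ belongs to $\cP_{d-1}(\Omega_{\le j})$.
\end{lemma}
\begin{proof}
Write $g=e(P)$. In $P(u,y)-P(u,y')$, the terms with $I\subseteq[j]$ cancel. Every other term involves $|I\cap[j]|\le d-1$ coordinates of $u$.
\end{proof}

\subsection{Algorithm for Span Recovery over Phases}

The procedure $\Sweep_d$ is given in Algorithm \ref{alg:sweep}. For an accuracy $\eps\in(0,1]$, its parameters are
\begin{equation}\label{eq:params}
N=\frac{2nq}{\eps},\qquad r=\left\lceil\frac{(120n)^2}{\eps^4}\right\rceil,\qquad \rho=\frac{\eps^2}{16nq},\qquad \lambda=\frac{\rho^2}{32},\qquad \ell=\lceil C\log N\rceil,
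\end{equation}
where $C$ is a sufficiently large absolute constant. Each recursive call computes its own parameters.

At cut $i$, the algorithm draws suffixes $y^i_1,\dots,y^i_r$ and builds a model $p^i_b:\Omega_{\le i}\to[-1,1]$ of each restriction $f^i_b=f(\cdot,y^i_b)$. The models need not be close to the restrictions in $L_2$. We ask only that they pass certain tests. The list of \textit{tests} at cut $i$ is
\begin{equation}\label{eq:tests}
\cT_i=\big\{p^i_{b}:b\in[r]\big\}\ \cup\ \big\{p^{i-1}_{b}\cdot\one[c_i(x_i)=a]:b\in[r],\ a\in[q]\big\},
\end{equation}
and we call cut $i$ \textit{closed} if
\begin{equation}\label{eq:closed}
\|(f^i_b-p^i_b)\,t\|_{[d-1]}\le\rho\qquad\text{for all }b\in[r]\text{ and all }t\in\cT_i.
\end{equation}

\begin{algorithm}[t]
\caption{$\Sweep_d(f,\eps)$: Span Recovery over Phases\label{alg:sweep}}
If $d=0$, query $\lceil3/\eps^2\rceil$ random points and \Return the sign of the average label\;
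Draw $y^0_1,\dots,y^0_r\sim\mu$. Query each $y^0_b$, and let $p^0_b\in\{-1,1\}$ be a random sign whose mean is the label\;
\For{$i=1,\dots,n$}{
  Draw $y^i_1,\dots,y^i_r\sim\mu_{>i}$, and let $f^i_b=f(\cdot,y^i_b)$\;
  Compute $p^i_1,\dots,p^i_r$ by $\Fit(i)$\;
}
\Return $h=\frac1r\sum_{b=1}^rp^n_b$\;
\end{algorithm}

\begin{algorithm}[t]
\caption{$\Fit(i)$: Closing a Cut\label{alg:fit}}
Set $p^i_1=\dots=p^i_r=0$\;
\For{at most $\lfloor r/\lambda^2\rfloor+1$ rounds}{
  \For{each $b\in[r]$, each $t$ in the current list $\cT_i$, and each of $\ell$ repetitions}{
    $w\leftarrow\Sweep_{d-1}\big(\tfrac12(f^i_b-p^i_b)t,\ \rho/2\big)$, run on $\Omega_{\le i}$\;
    Estimate $\ip{f^i_b-p^i_b}{tw}$ from $\lceil8\ell/\lambda^2\rceil$ fresh random points\;
  }
  If every estimate in this round is below $2\lambda$, stop\;
  Otherwise, take one triple $(b,t,w)$ with estimate at least $2\lambda$, and set $p^i_b\leftarrow\clip(p^i_b+\lambda tw)$\;
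}
\end{algorithm}

Algorithm \ref{alg:fit} closes a cut by repairing one violated test at a time. Its recursive call needs an oracle, which on input $u$ queries $f$ at $(u,y^i_b)$ and returns $\frac12(Y-p^i_b(u))t(u)\in[-1,1]$. Each repair changes the list of tests. However, it also lowers the total squared error of the models, so the process must end. The following lemma is proved in Appendix \ref{app:phase}.

\begin{lemma}\label{lem:fit}
Let $d\ge1$, and suppose that $\Sweep_{d-1}$ has the correctness guarantee of Theorem \ref{thm:phase}. Then for any suffixes and any models at cut $i-1$, the procedure $\Fit(i)$ closes cut $i$ with probability at least $1-\frac1{6n}$.
\end{lemma}

We now explain why closed cuts preserve correlation. Fix a phase $g\in\cP_d(\Omega)$, which is used only in the analysis. Let $M=f\overline g$, so that $\E M=\ip fg$. For $0\le i\le n$, put $g^i_b=g(\cdot,y^i_b)$ and define three functions on $\Omega_{\le i}$:
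\[M_i(u)=\E_{y\sim\mu_{>i}}M(u,y),\qquad \widehat M_i=\frac1r\sum_{b=1}^rf(\cdot,y^i_b)\,\overline{g^i_b},\qquad S_i=\frac1r\sum_{b=1}^rp^i_b\,\overline{g^i_b}.\]
All three have modulus at most $1$. Since $\mu$ is a product distribution, $M_i$ is the conditional expectation of $M$ given the first $i$ coordinates. The function $\widehat M_i$ estimates $M_i$ from the sampled restrictions, and $S_i$ is the same expression with the models in place of the restrictions. We view $S_i$ as a predictor of $M$. The next lemma is the central step of the paper.

\begin{lemma}\label{lem:step}
If $1\le i\le n$ and cut $i$ is closed, then
\[\|M-S_i\|^2\le\|M-S_{i-1}\|^2+4q\rho+4\|M_i-\widehat M_i\|.\]
\end{lemma}
\begin{proof}
We first show that $\widehat M_i-S_i$ is nearly orthogonal to both $S_i$ and $S_{i-1}$. We have
\[\ip{\widehat M_i-S_i}{S_i}=\frac1{r^2}\sum_{b,b'}\Big\langle (f^i_b-p^i_b)\,p^i_{b'},\ g^i_b\,\overline{g^i_{b'}}\Big\rangle.\]
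By Lemma \ref{lem:ratio} the second argument lies in $\cP_{d-1}(\Omega_{\le i})$, and $p^i_{b'}$ is a test. So \eqref{eq:closed} gives
\begin{equation}\label{eq:same}
|\ip{\widehat M_i-S_i}{S_i}|\le\rho.
\end{equation}
For each non-empty cell $a$ of $\Omega_i$, choose a point $z_a$ in it, and for $u\in\Omega_{\le i-1}$ let
\[L_{a,b,b'}(u)=g(u,z_a,y^i_b)\,\overline{g(u,y^{i-1}_{b'})}.\]
Both $(z_a,y^i_b)$ and $y^{i-1}_{b'}$ lie in $\Omega_{>i-1}$. Hence $L_{a,b,b'}\in\cP_{d-1}(\Omega_{\le i-1})\subseteq\cP_{d-1}(\Omega_{\le i})$ by Lemma \ref{lem:ratio}. Because $g$ depends on $x_i$ only through its cell,
\[\ip{\widehat M_i-S_i}{S_{i-1}}=\frac1{r^2}\sum_{b,b'}\sum_a\Big\langle (f^i_b-p^i_b)\,p^{i-1}_{b'}\,\one[c_i(x_i)=a],\ L_{a,b,b'}\Big\rangle.\]
Applying \eqref{eq:closed} with the second family of tests in \eqref{eq:tests}, we obtain
\begin{equation}\label{eq:prev}
|\ip{\widehat M_i-S_i}{S_{i-1}}|\le q\rho.
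\end{equation}
Now let $\Delta=S_i-S_{i-1}$. This function depends only on the first $i$ coordinates, and $\|\Delta\|\le2$. By \eqref{eq:same}, \eqref{eq:prev} and the Cauchy--Schwarz inequality,
\[|\ip{M-S_i}{\Delta}|=|\ip{M_i-S_i}{\Delta}|\le(q+1)\rho+2\|M_i-\widehat M_i\|.\]
The lemma follows from $\|M-S_{i-1}\|^2=\|M-S_i\|^2+2\,\mathrm{Re}\ip{M-S_i}{\Delta}+\|\Delta\|^2$ and $q+1\le2q$.
\end{proof}

At the first cut, $S_0$ is a constant close to $\E M$, so its squared error is about $\|f\|^2-|\ip fg|^2$. At the last cut the suffixes are empty. Thus $S_n=h\overline g$, and its squared error is exactly $\|f-h\|^2$. Chaining Lemma \ref{lem:step} between these two ends gives the main theorem of this section. The details, including the running time, are in Appendix \ref{app:phase}.

\begin{theorem}\label{thm:phase}
Let $d\ge0$ and $\eps\in(0,1]$. Given samples from $\mu$ and an oracle for $f:\Omega\to[-1,1]$, the procedure $\Sweep_d(f,\eps)$ runs in time $(2nq/\eps)^{O(12^d)}$ and returns a circuit $h:\Omega\to[-1,1]$. Its queries can be made non-adaptive. If $\|f\|_{[d]}\ge\eps$, then $\ip fh\ge\eps^2/4$ with probability at least $2/3$.
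\end{theorem}

\section{Thresholds of Polynomials}\label{sec:ptf}

We now take $\Omega=\R^n$. For integers $d,k\ge1$ and a real $B\ge1$, let $\cC(d,k,B)$ be the class of all finite sums
\[G(x)=\sum_ja_j\,\psi_j\big(\sign(P_{j,1}(x)),\dots,\sign(P_{j,k}(x))\big),\qquad\sum_j|a_j|\le B,\]
where the $a_j$ are real, the $P_{j,l}$ are real polynomials of degree at most $d$, and the functions $\psi_j:\{-1,1\}^k\to[-1,1]$ are arbitrary. The number of terms is unrestricted. In particular, $\cC(d,1,1)$ contains all PTFs of degree $d$.

To connect this class with Section \ref{sec:phase}, we say that a function has \textit{phase weight at most $K$} if it is a finite sum $\sum_j\alpha_jg_j$ with $g_j\in\cP_d(\Omega)$ and $\sum_j|\alpha_j|\le K$. Phase weight is subadditive, and it is submultiplicative because $\cP_d(\Omega)$ is closed under products. On a finite grid, a PTF can be written with integer coefficients of polynomial bit length, and the Fourier $\ell_1$ norm of a threshold grows only logarithmically with its range. This gives the following bound.

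\begin{proposition}\label{prop:weight}
Let $P$ have order $d\ge1$ with respect to $q$ cells per coordinate, and let $D=(nq+1)^d$. Then $\one[P\ge0]$ has phase weight at most $2D^2$.
\end{proposition}

For general marginals we build the cells from unlabeled samples. A non-zero univariate polynomial of degree $d$ has at most $d$ roots, so moving each coordinate within its cell rarely changes the value of a PTF.

\begin{lemma}\label{lem:cells}
Let $\tau\in(0,1/2)$. In time $\poly(n,d,k,B,1/\tau)$, using only samples from $\mu$, we can partition each coordinate axis into at most $q=\poly(n,d,k,B,1/\tau)$ intervals so that the following holds with probability at least $0.99$. For all $F:\R^n\to[-1,1]$ and all $G\in\cC(d,k,B)$,
\[|\ip FG|\le K\|F\|_{[d]}+\tau,\qquad\text{where }K=B\big(5(nq+1)^{2d}\big)^k.\]
\end{lemma}

\subsection{The Agnostic Learning Algorithm}

Algorithm \ref{alg:learn} keeps a real-valued circuit $H$. From $H$ it derives a hypothesis $h_H$ and a residual $F_H:\R^n\to[-1,1]$. With $\omega(t)=\min\{1,\max\{0,1-t\}\}$, these are
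\[\begin{array}{lll}
\text{for classification:}&h_H=\sign(H),&F_H(x)=\E[\,Y\omega(YH(x))\mid x\,],\\[3pt]
\text{for regression:}&h_H=H,&F_H(x)=\tfrac12(f(x)-H(x)).
\end{array}\]
In the regression case $H$ is kept in $[-1,1]$. In either case, one label at $x$ simulates one query to $F_H$ at $x$. If some $G\in\cC(d,k,B)$ correlates with the residual, then by Lemma \ref{lem:cells} so does a phase, and Theorem \ref{thm:phase} supplies a direction in which to improve $H$. Appendix \ref{app:ptf} contains the proofs of all statements in this section.

\begin{algorithm}[t]
\caption{Agnostic Learning with Non-Adaptive Queries\label{alg:learn}}
Set $\tau=\eps/16$, and obtain the cells and the number $K$ from Lemma \ref{lem:cells}\;
Set $\alpha=\tau/K$, $\eta=\alpha^2/16$ and $H=0$\;
\For{at most $\lfloor1/\eta^2\rfloor+1$ rounds}{
  Take as candidates $-h_H$ and the outputs of $O(\log(1/\eta))$ independent runs of $\Sweep_d(F_H,\alpha)$\;
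  For each candidate $w$, estimate $\ip{F_H}{w}$ from $O(\eta^{-2}\log(1/\eta))$ fresh random points\;
  If every estimate is below $2\eta$, leave the loop\;
  Otherwise, take a candidate $w$ with estimate at least $2\eta$. Set $H\leftarrow H+\eta w$ for classification, or $H\leftarrow\clip(H+\eta w)$ for regression\;
}
\Return $h_H$\;
\end{algorithm}

\begin{theorem}\label{thm:main}
Let $\mu$ be an unknown product distribution on $\R^n$, and let $\eps,\delta\in(0,1/2)$. There is an algorithm which uses samples from $\mu$ and non-adaptive queries, runs in time $(nkB/\eps)^{k2^{O(d)}}\cdot\poly(\log(1/\delta))$, and with probability at least $1-\delta$ returns a circuit $h$ with the following guarantee.
\begin{enumerate}
\item (Classification) For labels in $\{-1,1\}$, the circuit takes values in $\{-1,1\}$, and
\[\Pr[h(x)\ne Y]\le\inf_{G\in\cC(d,k,B)}\tfrac12\,\E\big[\max\{0,1-YG(x)\}\big]+\eps.\]
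In particular, $\Pr[h(x)\ne Y]\le\Pr[G(x)\ne Y]+\eps$ for every $\{-1,1\}$-valued $G\in\cC(d,k,B)$.
\item (Regression) For labels in $[-1,1]$,
\[\E[(h(x)-Y)^2]\le\inf_{G\in\cC(d,k,B)}\E[(G(x)-Y)^2]+\eps.\]
\end{enumerate}
On the domain $\{-1,1\}^n$, the running time improves to $\big(B(2n)^k/\eps\big)^{2^{O(d)}}\cdot\poly(\log(1/\delta))$.
\end{theorem}

\begin{corollary}\label{cor:apps}
Under any product distribution, the following tasks can be solved with samples and non-adaptive queries, with success probability $0.99$.
\begin{enumerate}
\item Suppose the labels are $\sign(a_0+\sum_ja_j\,\sign(P_j(x)))$, where $\deg P_j\le d$ and the $a_j$ are integers with $\sum_{j\ge0}|a_j|\le B$. Then error $\eps$ can be achieved in time $(nB/\eps)^{2^{O(d)}}$.
\item Consider the networks $\sum_ja_j\phi_j(P_j(x))$ of any width, where $\deg P_j\le d$, $\sum_j|a_j|\le B$, and the $\phi_j:\R\to[-1,1]$ are unknown monotone functions. For arbitrary labels in $[-1,1]$, square loss within $\eps$ of the best such network can be achieved in time $(nB/\eps)^{2^{O(d)}}$.
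\item On $\{-1,1\}^n$, circuits of any depth with $k$ gates, each a PTF of degree $d$, can be agnostically learned to error $\opt+\eps$ in time $((2n)^k/\eps)^{2^{O(d)}}$.
\end{enumerate}
\end{corollary}

For $k\le n^{0.99}$, $d=o(\log n)$ and $\eps\ge1/\poly(n)$, the third bound is $2^{n^{0.99+o(1)}}$, compared with about $2^{n-n/(d+1)}$ in \cite{Kar24}. We do not know the best dependence on $d$. We note that replacing $2^{O(d)}$ by $\poly(d)$ in Theorem \ref{thm:main} would give a quasi-polynomial time learner for $\mathsf{ACC}^0$, since every function in that class is a symmetric function of quasi-polynomially many conjunctions of polylogarithmic width \cite{BT94}.

\begin{thebibliography}{DKKTZ24}

\bibitem[BBK+25]{BBK25}
A. Bakshi, J. Bostanci, W. Kretschmer, Z. Landau, J. Li, A. Liu, R. O'Donnell, and E. Tang.
Learning the closest product state. In {\em STOC}, 2025. arXiv:2411.04283.

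\bibitem[BC25]{BC25}
J. Bri\"et and D. Castro-Silva.
A near-optimal quadratic Goldreich--Levin algorithm. arXiv preprint, 2025.

\bibitem[BNS92]{BNS92}
L. Babai, N. Nisan, and M. Szegedy.
Multiparty protocols, pseudorandom generators for logspace, and time-space trade-offs. {\em Journal of Computer and System Sciences}, 45(2), 1992.

\bibitem[BT94]{BT94}
R. Beigel and J. Tarui.
On ACC. {\em Computational Complexity}, 4, 1994.

\bibitem[CPF+10]{CPF10}
M. Cramer, M. Plenio, S. Flammia, R. Somma, D. Gross, S. Bartlett, O. Landon-Cardinal, D. Poulin, and Y.-K. Liu.
Efficient quantum state tomography. {\em Nature Communications}, 1, 2010.

\bibitem[DHK+10]{DHK10}
I. Diakonikolas, P. Harsha, A. Klivans, R. Meka, P. Raghavendra, R. Servedio, and L.-Y. Tan.
Bounding the average sensitivity and noise sensitivity of polynomial threshold functions. In {\em STOC}, 2010.

\bibitem[DKKLZ24]{DKKLZ24}
I. Diakonikolas, D. Kane, V. Kontonis, S. Liu, and N. Zarifis.
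Super non-singular decompositions of polynomials and their application to robustly learning low-degree PTFs. In {\em STOC}, 2024.

\bibitem[DKKTZ24]{DKKTZ24}
I. Diakonikolas, D. Kane, V. Kontonis, C. Tzamos, and N. Zarifis.
Agnostically learning multi-index models with queries. In {\em FOCS}, 2024. arXiv:2312.16616.

\bibitem[DKM+26]{DKM26}
I. Diakonikolas, D. Kane, M. Ma, L. Ren, and T. Tran.
Beyond multi-index models: Learning intersections of degree-2 PTFs. arXiv:2611.05114, 2026.

\bibitem[DKPZ21]{DKPZ21}
I. Diakonikolas, D. Kane, T. Pittas, and N. Zarifis.
The optimality of polynomial regression for agnostic learning under Gaussian marginals in the SQ model. In {\em COLT}, 2021.

\bibitem[DKR23]{DKR23}
I. Diakonikolas, D. Kane, and L. Ren.
Near-optimal cryptographic hardness of agnostically learning halfspaces and ReLU regression under Gaussian marginals. In {\em ICML}, 2023.

\bibitem[DKS18]{DKS18}
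I. Diakonikolas, D. Kane, and A. Stewart.
Learning geometric concepts with nasty noise. In {\em STOC}, 2018.

\bibitem[Fel09]{Fel09}
V. Feldman.
On the power of membership queries in agnostic learning. {\em Journal of Machine Learning Research}, 10:163--182, 2009.

\bibitem[Fel10]{Fel10}
V. Feldman.
Distribution-specific agnostic boosting. In {\em Innovations in Computer Science}, 2010.

\bibitem[FK99]{FK99}
A. Frieze and R. Kannan.
Quick approximation to matrices and applications. {\em Combinatorica}, 19(2), 1999.

\bibitem[GKK08]{GKK08}
P. Gopalan, A. Kalai, and A. Klivans.
A query algorithm for agnostically learning DNF? In {\em COLT}, 2008.

\bibitem[GKM12]{GKM12}
P. Gopalan, A. Klivans, and R. Meka.
Learning functions of halfspaces using prefix covers. In {\em COLT}, 2012.

\bibitem[GKM15]{GKM15}
P. Gopalan, D. Kane, and R. Meka.
Pseudorandomness via the discrete Fourier transform. In {\em FOCS}, 2015.

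\bibitem[GL89]{GL89}
O. Goldreich and L. Levin.
A hard-core predicate for all one-way functions. In {\em STOC}, 1989.

\bibitem[Gow01]{Gow01}
W. T. Gowers.
A new proof of Szemer\'edi's theorem. {\em Geometric and Functional Analysis}, 11(3), 2001.

\bibitem[Hau92]{Hau92}
D. Haussler.
Decision theoretic generalizations of the PAC model for neural net and other learning applications. {\em Information and Computation}, 100(1), 1992.

\bibitem[HKRR18]{HKRR18}
\'U. H\'ebert-Johnson, M. Kim, O. Reingold, and G. Rothblum.
Multicalibration: Calibration for the (computationally-identifiable) masses. In {\em ICML}, 2018.

\bibitem[JWZ20]{JWZ20}
R. Jayaram, D. Woodruff, and Q. Zhang.
Span recovery for deep neural networks with applications to input obfuscation. In {\em ICLR}, 2020. arXiv:2002.08202.

\bibitem[Kan11]{Kan11}
D. Kane.
The Gaussian surface area and noise sensitivity of degree-$d$ polynomial threshold functions. {\em Computational Complexity}, 20(2), 2011.

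\bibitem[Kar24]{Kar24}
A. Karchmer.
Agnostic membership query learning with nontrivial savings: New results and techniques. In {\em ALT}, 2024. arXiv:2311.06690.

\bibitem[KK09]{KK09}
A. Kalai and V. Kanade.
Potential-based agnostic boosting. In {\em NIPS}, 2009.

\bibitem[KKMS08]{KKMS08}
A. Kalai, A. Klivans, Y. Mansour, and R. Servedio.
Agnostically learning halfspaces. {\em SIAM Journal on Computing}, 37(6), 2008.

\bibitem[KLT23]{KLT23}
D. Kim, A. Li, and J. Tidor.
Cubic Goldreich--Levin. In {\em SODA}, 2023.

\bibitem[KM93]{KM93}
E. Kushilevitz and Y. Mansour.
Learning decision trees using the Fourier spectrum. {\em SIAM Journal on Computing}, 22(6), 1993.

\bibitem[KOS08]{KOS08}
A. Klivans, R. O'Donnell, and R. Servedio.
Learning geometric concepts via Gaussian surface area. In {\em FOCS}, 2008.

\bibitem[KSS94]{KSS94}
M. Kearns, R. Schapire, and L. Sellie.
Toward efficient agnostic learning. {\em Machine Learning}, 17, 1994.

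\bibitem[O'D14]{OD14}
R. O'Donnell.
{\em Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem[PSW26]{PSW26}
L. Pesenti, L. Slot, and M. Wiedmer.
Agnostic learning in (almost) optimal time via Gaussian surface area. arXiv:2603.06027, 2026.

\bibitem[Mur71]{Mur71}
S. Muroga.
{\em Threshold Logic and Its Applications}. Wiley, 1971.

\bibitem[Tie23]{Tie23}
S. Tiegel.
Hardness of agnostically learning halfspaces from worst-case lattice problems. In {\em COLT}, 2023.

\bibitem[TTV09]{TTV09}
L. Trevisan, M. Tulsiani, and S. Vadhan.
Regularity, boosting, and efficiently simulating every high-entropy distribution. In {\em CCC}, 2009.

\bibitem[TW14]{TW14}
M. Tulsiani and J. Wolf.
Quadratic Goldreich--Levin theorems. {\em SIAM Journal on Computing}, 43(2), 2014.

\end{thebibliography}

\appendix

\section{Missing Proofs from Section \ref{sec:phase}}\label{app:phase}

The two proofs in this appendix form a single induction on $d$.

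\begin{proof}[Proof of Lemma \ref{lem:fit}]
We drop the superscript $i$. There are at most $R=\lfloor r/\lambda^2\rfloor+1$ rounds, and each examines $r^2(q+1)$ pairs $(b,t)$. Condition on everything that precedes a given round. This fixes the models and the tests for that round. Call a pair \textit{violated} if $\|(f_b-p_b)t\|_{[d-1]}>\rho$.

For a violated pair, each recursive call returns with probability at least $2/3$ a circuit $w$ with $\ip{\frac12(f_b-p_b)t}{w}\ge(\rho/2)^2/4$. Equivalently,
\begin{equation}\label{eq:witness}
\ip{f_b-p_b}{tw}\ge\rho^2/8=4\lambda.
\end{equation}
So the probability that none of the $\ell$ calls for this pair satisfies \eqref{eq:witness} is at most $3^{-\ell}$. Next, each estimate is an average of at least $8\ell/\lambda^2$ independent unbiased terms in $[-2,2]$. By Hoeffding's inequality, it errs by more than $\lambda$ with probability at most $2e^{-\ell}$. The probability that a failure of either kind ever occurs is therefore at most
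\[Rr^2(q+1)\big(3^{-\ell}+2\ell e^{-\ell}\big)\le\frac1{6n}.\]
Here we used that $R,r,q,n\le N^{O(1)}$, that $N\ge2$, and that the constant $C$ in \eqref{eq:params} is large. Assume from now on that no failure occurs.

Whenever a triple $(b,t,w)$ is used for an update, we have $\ip{f_b-p_b}{tw}\ge\lambda$. Since $|f_b|\le1$, clipping does not increase the distance to $f_b$. Since $|tw|\le1$, it follows that
\[\|f_b-\clip(p_b+\lambda tw)\|^2\le\|f_b-p_b\|^2-2\lambda\ip{f_b-p_b}{tw}+\lambda^2\le\|f_b-p_b\|^2-\lambda^2.\]
The other models are unchanged. The sum $\sum_b\|f_b-p_b\|^2$ is non-negative and is initially at most $r$, so there are fewer than $R$ updates. The procedure thus stops in a round in which all estimates are below $2\lambda$. By \eqref{eq:witness}, a violated pair would have produced an estimate of at least $3\lambda$ in that round. Hence no pair is violated for the final models and their tests, which is \eqref{eq:closed}.
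\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:phase}]
\textit{Correctness.} For $d=0$ we have $\|f\|_{[0]}=|\E f|\ge\eps$. By Chebyshev's inequality, the average label differs from $\E f$ by less than $\eps$ with probability at least $2/3$. It then has the same sign as $\E f$, and $\ip fh=|\E f|\ge\eps^2/4$.

Now let $d\ge1$, and assume the theorem for $d-1$. Before the algorithm is run, fix $g\in\cP_d(\Omega)$ with $|\ip fg|\ge\eps$. Define $M,M_i,\widehat M_i,S_i$ as in Section \ref{sec:phase}, and let
\[Z=|S_0-\E M|^2+4\sum_{i=1}^n\|M_i-\widehat M_i\|.\]
For each fixed $u$, the value $\widehat M_i(u)$ is an average of $r$ independent variables with mean $M_i(u)$ and modulus at most $1$. Integrating over $u$ gives $\E\|M_i-\widehat M_i\|^2\le1/r$. Similarly, $S_0$ is the average of the independent variables $p^0_b\,\overline{g(y^0_b)}$, which have mean $\E M$ and modulus $1$. So $\E|S_0-\E M|^2\le1/r$, and
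\[\E Z\le\frac1r+\frac{4n}{\sqrt r}\le\frac{5n}{\sqrt r}\le\frac{\eps^2}{24}.\]
By Markov's inequality, $Z\le\eps^2/4$ with probability at least $5/6$. By Lemma \ref{lem:fit}, all $n$ cuts are closed with probability at least $5/6$. Both events hold with probability at least $2/3$, and we assume that they do.

Since $S_0$ is constant and $|g|=1$,
\[\|M-S_0\|^2=\|M\|^2-|\E M|^2+|S_0-\E M|^2\le\|f\|^2-\eps^2+|S_0-\E M|^2.\]
At cut $n$ we have $g^n_b=g$ for all $b$, so $M-S_n=(f-h)\overline g$. Summing Lemma \ref{lem:step} over $i=1,\dots,n$ yields
\[\|f-h\|^2=\|M-S_n\|^2\le\|f\|^2-\eps^2+Z+4nq\rho\le\|f\|^2-\frac{\eps^2}2.\]
Expanding the left side gives $2\ip fh\ge\eps^2/2+\|h\|^2$, and hence $\ip fh\ge\eps^2/4$.

\medskip\noindent\textit{Running time.} Let $T_d(N)$ be the worst-case running time over instances with $2nq/\eps\le N$, where an oracle call has unit cost. This also bounds the size of the output circuit. Clearly $T_0(N)\le N^{O(1)}$. For $d\ge1$, a recursive call has at most $n$ coordinates and accuracy $\rho/2$. Its size parameter is therefore at most $4nq/\rho\le16N^2\le N^6$. The total number of recursive calls, updates, and points used for estimates is $N^{O(1)}$.

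We store all models, at all cuts, as gates of a \textit{single} circuit. An update appends the circuit $w$ and $O(1)$ further gates, which refer to the existing gates for $p^i_b$ and $t$. These gates need not be copied, since all of them read coordinates of the same input point. Moreover, $w$ is built from constants and cell indicators, and contains no oracle calls. So the shared circuit always has size at most $N^{O(1)}T_{d-1}(N^6)$. Answering an oracle call of a recursive run takes one query and one evaluation of this circuit. Therefore
\[T_d(N)\le N^{C'}\,T_{d-1}(N^6)^2\]
for an absolute constant $C'$. If $T_{d-1}(N)\le N^{\kappa}$ for all $N\ge2$, then $T_d(N)\le N^{C'+12\kappa}$. By induction, $T_d(N)\le N^{O(12^d)}$.

\medskip\noindent\textit{Non-adaptivity.} For $d=0$ the queries are independent samples. For $d\ge1$, draw all the suffixes $y^i_b$ in advance. The possible recursive calls are indexed by the cut $i$, the round, the index $b$, the position of $t$ in the list \eqref{eq:tests}, and the repetition. This index set does not depend on the labels. By induction, the query points $u$ of each call can be generated without knowing its oracle. The same is true of the points used for the estimates. Each such $u$ requires one label, at $(u,y^i_b)$. We make all these queries at the start, together with those at the points $y^0_b$, and discard the labels that belong to rounds which are never reached. The time bound above already counts every possible round.
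\end{proof}

\section{Missing Proofs from Section \ref{sec:ptf}}\label{app:ptf}

\begin{proof}[Proof of Proposition \ref{prop:weight}]
We first make the coefficients integral, by the classical argument for threshold gates \cite{Mur71}. Let $\chi(x)$ be the vector of all products of at most $d$ cell indicators from distinct coordinates, including the empty product. It has at most $D$ entries, each $0$ or $1$. The functions of order $d$ are exactly those of the form $\theta^T\chi(x)$. Since $\chi$ takes finitely many values, a positive multiple of the coefficient vector of $P$ satisfies the finite system
\[\theta^T\chi(x)\ge0\ \text{ whenever }P(x)\ge0,\qquad\theta^T\chi(x)\le-1\ \text{ whenever }P(x)<0.\]
A minimal face of this polyhedron is an affine subspace, obtained by turning some of the constraints into equations. Choose a maximal non-singular square submatrix of these equations, and set the variables outside it to zero. By Cramer's rule, we get a feasible point whose entries are ratios of determinants with a common denominator. All these determinants are integers of absolute value at most $D!$. Multiplying by the absolute value of the denominator preserves feasibility. Thus there is an integer-valued $Q$ of order $d$ with $\one[Q\ge0]=\one[P\ge0]$ and $|Q|\le W$, where $W=D\cdot D!$.

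Next, expand the threshold in the Fourier basis of the integers modulo $2W+1$. For all integers $|t|\le W$,
\[\one[t\ge0]=\sum_{|j|\le W}\alpha_j\,e\Big(\frac{jt}{2W+1}\Big),\qquad\alpha_j=\frac1{2W+1}\sum_{s=0}^{W}e\Big(\frac{-js}{2W+1}\Big).\]
We have $|\alpha_0|\le1$. For $j\ne0$, summing the geometric series gives
\[|\alpha_j|\le\frac1{(2W+1)\,|\sin(\pi j/(2W+1))|}\le\frac1{2|j|}.\]
Substitute $t=Q(x)$. Each function $e(jQ/(2W+1))$ lies in $\cP_d(\Omega)$, so the phase weight is at most $2+\ln W\le2+(D+1)\ln D$. This is at most $2D^2$ because $D\ge2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cells}]
Let $\beta=\tau/(2ndkB)$, $J=\lceil2/\beta\rceil$ and $m=\lceil J\ln(100nJ)\rceil$. Draw $m$ samples from $\mu$. On axis $i$, the cells are the sampled values, as singletons, together with the open intervals that remain when these values are removed. There are at most $q=2m+1$ cells.

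We claim that with probability at least $0.99$, every open cell has mass at most $\beta$. Realize a sample from $\mu_i$ as the quantile function of $\mu_i$ applied to a uniform point of $(0,1)$, and split $(0,1)$ into $J$ equal pieces. Except with probability $nJe^{-m/J}\le0.01$, every piece on every axis contains one of the uniform points. The quantile function is monotone, so the preimage of an interval of mass more than $\beta$ is an interval of length more than $2/J$. This preimage contains a whole piece, so the interval contains a sample and is not an open cell. This proves the claim. We now fix cells with this property.

For each axis $i$ and cell $a$, independently draw a representative $z_{i,a}$ from $\mu_i$ conditioned on that cell. If the cell has mass zero, take any of its points. For an independent $x\sim\mu$, let $\tilde x_i=z_{i,c_i(x_i)}$. The pairs $(x_i,\tilde x_i)$ are independent across $i$, and the two members of each pair lie in the same cell.

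Let $P$ be a polynomial of degree at most $d$, and change $x$ into $\tilde x$ one coordinate at a time. At step $i$, condition on the other coordinates. Then $P$ restricts to a univariate polynomial which is either identically zero or has at most $d$ roots. In the first case $\sign(P)$ does not change. In the second, it can change only if $x_i$ lies in an open cell containing a root, which has probability at most $d\beta$. Hence $\Pr[\sign(P(x))\ne\sign(P(\tilde x))]\le nd\beta$. For any $G\in\cC(d,k,B)$, it follows that
\[\E|G(x)-G(\tilde x)|\le2B\cdot k\cdot nd\beta=\tau.\]
Given $G$, fix representatives for which the expectation over $x$ alone is at most $\tau$, and set $\widetilde G(x)=G(\tilde x)$.

A monomial of degree at most $d$ involves at most $d$ coordinates, so each function $x\mapsto P_{j,l}(\tilde x)$ has order $d$. By Proposition \ref{prop:weight}, the indicator that it is non-negative has phase weight at most $2D^2$. The complementary indicator has phase weight at most $2D^2+1\le3D^2$. Write $\psi_j$ as a sum over the $2^k$ sign patterns, each term being a coefficient in $[-1,1]$ times a product of $k$ such indicators. This sum has phase weight at most $(2D^2+3D^2)^k$. So $\widetilde G$ has phase weight at most $K$, and
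\[|\ip FG|\le|\ip F{\widetilde G}|+\E|G-\widetilde G|\le K\|F\|_{[d]}+\tau.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first analyze one run of Algorithm \ref{alg:learn}. By Lemma \ref{lem:cells}, Theorem \ref{thm:phase}, Hoeffding's inequality and a union bound over the rounds, the following all hold with probability at least $0.9$:
\begin{itemize}
\item the conclusion of Lemma \ref{lem:cells};
\item every estimate is within $\eta$ of its true value;
\item in every round with $\|F_H\|_{[d]}\ge\alpha$, some candidate $w$ has $\ip{F_H}w\ge\alpha^2/4=4\eta$.
\end{itemize}
Assume these events. Then every update uses a function $w$ with $|w|\le1$ and $\ip{F_H}w\ge\eta$.

\medskip\noindent\textit{Termination.} For classification, let $\varphi(t)=\int_t^\infty\omega(s)\,ds$. Then $\varphi\ge0$ and $\varphi(0)=1/2$. Since $\omega$ is $1$-Lipschitz, $\varphi(t+s)\le\varphi(t)-\omega(t)s+s^2/2$. An update therefore lowers $\E[\varphi(YH(x))]$ by at least $\eta\ip{F_H}w-\eta^2/2\ge\eta^2/2$. For regression, $\|f-H\|^2$ is initially at most $1$, and an update lowers it by at least $4\eta\ip{F_H}w-\eta^2\ge\eta^2$. In both cases there are at most $1/\eta^2$ updates, so the loop ends in a round in which all estimates are below $2\eta$.

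In that round, every candidate has $\ip{F_H}w<3\eta\le\tau$. In particular $\|F_H\|_{[d]}<\alpha$. By Lemma \ref{lem:cells}, and since $-h_H$ is a candidate,
\begin{equation}\label{eq:stop}
\ip{F_H}G\le2\tau\quad\text{for all }G\in\cC(d,k,B),\qquad\text{and}\qquad-\ip{F_H}{h_H}\le\tau.
\end{equation}

\medskip\noindent\textit{Classification.} Let $V=\omega(YH(x))\in[0,1]$. If $h_H(x)\ne Y$, then $YH(x)\le0$ and so $V=1$. Hence
\[\ip{F_H}{h_H}=\E[VYh_H(x)]=\E V-2\,\Pr[h_H(x)\ne Y].\]
On the other hand, for every $G\in\cC(d,k,B)$,
\[\E V=\E[V(1-YG(x))]+\ip{F_H}G\le\E[\max\{0,1-YG(x)\}]+2\tau.\]
Together with \eqref{eq:stop}, these give $2\,\Pr[h_H(x)\ne Y]\le\E[\max\{0,1-YG(x)\}]+3\tau$. When $G$ takes values in $\{-1,1\}$, the expectation on the right equals $2\,\Pr[G(x)\ne Y]$.

\medskip\noindent\textit{Regression.} For every $G\in\cC(d,k,B)$, \eqref{eq:stop} gives
\begin{align*}
\E[(H(x)-Y)^2]-\E[(G(x)-Y)^2]&=\|f-H\|^2-\|f-G\|^2\\
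&=2\ip{f-H}{G-H}-\|G-H\|^2\\
&\le4\ip{F_H}{G}-4\ip{F_H}{H}\le12\tau.
\end{align*}

\medskip\noindent\textit{Confidence and running time.} In both cases, one run has excess loss at most $12\tau=3\eps/4$ with probability at least $0.9$. We perform $O(\log(1/\delta))$ independent runs, estimate the loss of each output to within $\eps/8$ on fresh random points, and return the best. The excess loss is then at most $\eps$ with probability at least $1-\delta$.

A run makes $\poly(K/\eps)$ calls to $\Sweep_d$, and the circuit $H$ consists of at most that many outputs and a constant number of further gates for each. By Theorem \ref{thm:phase}, a run takes time $(2nqK/\eps)^{2^{O(d)}}$, including the evaluations of $H$. The bounds on $q$ and $K$ in Lemma \ref{lem:cells} give $2nqK/\eps\le(nkB/\eps)^{O(kd^2)}$, and the stated running time follows. On $\{-1,1\}^n$ we use the two points of each coordinate as its cells. Then $\tilde x=x$ in the proof of Lemma \ref{lem:cells}, so that lemma holds with $q=2$, which gives the improved bound. Finally, a query to $F_H$ at $x$ uses only a label at $x$, whatever $H$ is. So the queries of all rounds can be made in advance, as in the proof of Theorem \ref{thm:phase}.
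\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:apps}]
For the first claim, let $G=1+2(a_0+\sum_ja_j\,\sign(P_j))$. This function lies in $\cC(d,1,2B+1)$. It takes odd integer values and has the same sign as the label, so $YG(x)\ge1$ everywhere. The infimum in the classification guarantee of Theorem \ref{thm:main} is therefore zero.

For the second claim, a monotone $\phi:\R\to[-1,1]$ is uniformly within $2/J$ of the function
\[t\mapsto-1+\frac2J\sum_{l=1}^J\one\big[\phi(t)\ge-1+2l/J\big].\]
Each set appearing here is empty, the whole line, or an open or closed half-line. So after substituting $t=P(x)$, each indicator is a function of one PTF of degree $d$. Letting $J\to\infty$ shows that every network in the statement is a uniform limit of members of $\cC(d,1,3B)$. The regression guarantee of Theorem \ref{thm:main} now applies.

For the third claim, fix a vector $s\in\{-1,1\}^k$ of values for the gates. After substituting these values for the gate inputs that come from other gates, each gate becomes a PTF of degree at most $d$ in $x$. By induction along the circuit, the gates take the values $s$ on input $x$ if and only if these $k$ PTFs take the values $s$. The circuit is the sum, over all $s$, of the indicator of this event times the output value specified by $s$. It thus agrees on $\{-1,1\}^n$ with a member of $\cC(d,k,2^k)$, and we apply the last statement of Theorem \ref{thm:main}.
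\end{proof}

\end{document}
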